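# Two-term asymptotics in Erdős's minimum-area problem for polynomial lemniscates

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\kappa_n$ be the least area of $\{|p|<1\}$ over monic polynomials of degree $n$ with all zeros in the closed unit disc. It was known that $\kappa_n\asymp1/\log n$. We prove that
$$\kappa_n=\frac{\pi}{2\log n}+\frac{\pi\log\log n}{\log^2n}+O\Big(\frac1{\log^2n}\Big).$$
We also prove that, for large $n$, every minimizer has all its zeros on the unit circle. The main tool is a growth inequality that gives the sharp constant in the Nazarov–Polterovich–Sodin area theorem.

## 1. Introduction

Write $D_r=\{|z|<r\}$, $\mathbb D=D_1$, $\mathbb T=\partial\mathbb D$, and $|E|$ for the area of $E$. Let $\mathcal P_n(X)$ be the set of monic polynomials of degree $n$ with all zeros in $X$. Put
$$\Lambda_p(t)=\{z\in\mathbb C:|p(z)|<t\},\qquad \kappa_n(X,t)=\inf_{p\in\mathcal P_n(X)}|\Lambda_p(t)|.$$

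### Previous results

The problem of estimating $\kappa_n(\overline{\mathbb D},1)$ is due to Erdős; see [EHP]. Pommerenke [Po] proved the lower bound $cn^{-4}$, and Wagner [Wa] proved the upper bound $C_\varepsilon(\log\log n)^{-1/2+\varepsilon}$. Krishnapur, Lundberg and Ramachandran [KLR] improved these to $c/\log n$ and $C/\log\log n$. Pendyala [P1] then proved the matching upper bound, so that
$$\frac c{\log n}\le\kappa_n(\overline{\mathbb D},1)\le\kappa_n(\mathbb T,1)\le\frac C{\log n}$$
with unspecified constants. He also showed that minimizers over $\mathcal P_n(\mathbb T)$ satisfy $|p|\le e$ on each fixed compact subset of $\mathbb D$ once $n$ is large.

For fixed $t>1$, [KLR] proves $\kappa_n(X,t)\asymp1/\log\log n$ for $X=\mathbb T,\overline{\mathbb D}$. That paper also asks whether minimizers over $\mathcal P_n(\overline{\mathbb D})$ have all their zeros on $\mathbb T$.

To my knowledge these are the best results so far. Other recent work treats general compact sets [GR, Tz], the inradius [GQ], and the order of magnitude in the higher-dimensional harmonic problem [Wn].

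### New results

**Theorem 1.** *For $X=\overline{\mathbb D}$ and for $X=\mathbb T$, as $n\to\infty$,*
$$\frac{\pi}{2\kappa_n(X,1)}=\log n-2\log\log n+O(1).$$
*More generally, uniformly for $1\le t\le e^{\sqrt n}$,*
$$\frac{\pi}{2\kappa_n(X,t)}=\log B+O(1),\qquad B=\min\Big\{\frac n{\log^2n},\ \log\frac n{\log t}\Big\},\tag{1}$$
*where the second entry is $+\infty$ when $t=1$.*

In particular, $\kappa_n(X,1)\log n\to\pi/2$, and the expansion in the abstract holds. For each fixed $t>1$ we get $\kappa_n(X,t)\log\log n\to\pi/2$. Formula (1) also describes the transition between these two regimes.

**Theorem 2.** *For all sufficiently large $n$, every minimizer $p$ of $|\Lambda_p(1)|$ over $\mathcal P_n(\overline{\mathbb D})$ has all its zeros on $\mathbb T$. Hence $\kappa_n(\overline{\mathbb D},1)=\kappa_n(\mathbb T,1)$. Moreover, with an absolute constant $c>0$,*
$$\Big|\frac{p(z)}{p(0)}-1\Big|\le\exp\Big(-\frac{cn}{\log^2n}\Big)\qquad\text{for }|z|\le1-\frac3{\log n}.$$

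This answers the question from [KLR] at level $1$ for large $n$, and it strengthens the normality statement of [P1].

The lower bounds rest on the following inequality.

**Theorem 3.** *Let $R\ge1$, and let $f$ be nonconstant and holomorphic near $\overline{D_{R+1}}$, with $f(0)\in(-\infty,0]$. Put*
$$\delta=\log\frac{\max_{|z|=R+1}|f|}{\max_{|z|=R}|f|}.$$
*Then, with an absolute constant $C$,*
$$\log(2+\delta)+\frac2\pi\,\big|\{z\in D_R:\operatorname{Re}f(z)<0\}\big|\ge2R-C.$$

Apart from textbook facts, we use only two estimates of Nazarov, Polterovich and Sodin [NPS, Theorems 2.2 and 1.8]. Let $h\not\equiv0$ be real and harmonic near $\overline{\mathbb D}$, with $h(0)=0$, and put
$$\beta^*(h)=\max\Big\{3,\ \log\frac{\sup_{\mathbb D}|h|}{\sup_{D_{1/2}}|h|}\Big\}.$$

* **(N1)** $|\{h<0\}\cap\mathbb D|\ge c/\log\beta^*(h)$.
* **(N2)** If $h$ has at most $d$ sign changes on $\mathbb T$, where $d\ge2$, then $|\{h<0\}\cap\mathbb D|\ge c/\log d$.

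Theorem 3 upgrades (N1) to its sharp form.

**Corollary 4.** *For such $h$,*
$$|\{h<0\}\cap\mathbb D|\ge\frac{\pi/2}{\log\beta^*(h)+C}.$$
*This is best possible apart from the value of $C$.*

### Method and conventions

The model is the function $\exp(e^z)$ on a strip of width $\pi$. Its real part has a given sign on asymptotically half of the strip. After scaling by $1/R$, this gives a channel of area about $\pi/(2R)$. For a polynomial of degree $n$, such a channel forces a boundary layer of area of order $e^R/n$. Minimizing the sum gives $e^R\asymp n/\log^2n$.

Several ideas are borrowed. The entire function in Section 2 is classical, and was used for area problems in [NPS] and [KLR]. Taking a very small multiple of a separating function is an idea from [P1]. Estimating area through $\nabla\arg f$ comes from [NPS]. Lemma 10 is a symmetrized form of the length–area principle of Ahlfors, Cartwright and Spencer; see [Ha]. The reflected polynomial in Section 5 is used for a path problem in [P2].

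The letters $c,C$ denote positive absolute constants that may change from line to line. Integrals over planar sets are taken with respect to area.

## 2. The construction

**Lemma 5.** *There is an entire function $F$ with $F(0)=0$ and $|F(z)|\le\exp(Ce^{|z|})$, such that*
$$|\{z\in D_R:\operatorname{Re}F(z)<2\}|\le\frac\pi2R+C\qquad(R>0).$$

*Proof.* For $|\sigma|\le1$ let $S_\sigma=\{x+iy:x>-\sigma,\ |y|<\pi+\sigma\}$. For $z\notin\partial S_\sigma$ put
$$\mathcal E(z)=e^{e^z}\mathbf 1_{S_\sigma}(z)+\frac1{2\pi i}\int_{\partial S_\sigma}\frac{e^{e^\zeta}}{z-\zeta}\,d\zeta .$$
The integrand decays doubly exponentially on the horizontal sides. By Cauchy's formula the value does not depend on $\sigma$, so $\mathcal E$ is entire.

Let $S=\{x>0,\ |y|<\pi/2\}$. Every $z$ is at distance at least $1$ from one of the contours $\partial S_{\pm1}$. Also, $e^{e^z}$ is bounded on $S_1\setminus S$ and on $S\setminus S_{-1}$. Hence $|\mathcal E(z)-e^{e^z}\mathbf 1_S(z)|\le C_*$ on $\mathbb C$, for an absolute constant $C_*$.

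Fix $b>0$ with $e^{e^b}\ge2C_*+2$, and put $F(z)=\mathcal E(b)-\mathcal E(z+b)$. The growth bound is clear. If $\operatorname{Re}F(z)<2$ and $z+b=x+iy$, then $x+iy\in S$ and $\cos(e^x\sin y)>0$.

Fix $y$ with $0<|y|<\pi/2$ and substitute $\xi=e^x|\sin y|$. The integrals $\int_1^\Xi\operatorname{sgn}(\cos\xi)\,d\xi/\xi$ are bounded for $\Xi\ge1$. So the set of $x\in(0,R+b)$ with $\cos\xi>0$ has length at most $R/2+\log(1/|\sin y|)+C$. Integrating in $y$ completes the proof. ∎

**Proof of the upper bound for $\kappa_n$ in Theorem 1.** Let $n$ be large and $1\le t\le e^{\sqrt n}$. Then $B\ge\frac12\log n$. Put
$$R=\log B-C_1,\qquad\varepsilon=ne^{-B},\qquad\gamma=e^{-n/\log^2n},$$
where $C_1>0$ is a constant so large that $|F|\le e^{B/2}$ on $\overline{D_{R+1}}$. We have $R\le\log n$ and $\varepsilon\ge\max\{\gamma,\log t\}$. Also
$$|\varepsilon F(Rz)|\le n^{3/4}\qquad(|z|\le1+1/R).$$

Let $P$ be the Taylor polynomial of order $d=\lfloor n/2\rfloor$ at $0$ of $H(z)=\exp(\varepsilon F(Rz))$. Cauchy's estimates on $|z|=1+1/R$ give
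$$|P/H-1|\le e^{2n^{3/4}}R\,(1+1/R)^{-d}\le\gamma/4\qquad\text{on }\overline{\mathbb D}.$$
In particular $P$ has no zeros in $\overline{\mathbb D}$.

We use the classical self-inversive construction
$$P^*(z)=z^n\overline{P(1/\bar z)},\qquad p=P+P^*.$$
Since $P(0)=1$, the polynomial $p$ is monic of degree $n$. The function $P^*/P$ is holomorphic in $\overline{\mathbb D}$, is unimodular on $\mathbb T$, and vanishes to order at least $n/2$ at $0$. Thus $|P^*/P|\le|z|^{n/2}$ in $\mathbb D$, and $p$ has no zeros in $\mathbb D$. Since $|p(z)|=|z|^n|p(1/\bar z)|$, it follows that $p\in\mathcal P_n(\mathbb T)$.

Put $s=3/\log^2n$. For $|z|\le1-s$ we have $|z|^{n/2}\le\gamma/4$, so
$$\log|p(z)|\ge\varepsilon\operatorname{Re}F(Rz)-\gamma.$$
The right side is at least $\log t$ wherever $\operatorname{Re}F(Rz)\ge2$. For $|z|\ge1/(1-s)$, reflection gives
$$\log|p(z)|\ge ns-n^{3/4}-1\ge\log t.$$
Lemma 5 therefore yields
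$$|\Lambda_p(t)|\le\frac{\pi R/2+C}{R^2}+Cs\le\frac\pi{2R}+\frac C{R^2}.$$
Hence $\pi/(2\kappa_n(X,t))\ge\log B-C$ for both choices of $X$. ∎

## 3. Two general lemmas

The first lemma says that, up to an error term, $\operatorname{Re}f$ is negative on half of the set where $|f'/f|$ is large.

**Lemma 6.** *Let $f$ be nonconstant and meromorphic near the closure of $\Omega=\{a<|z|<b\}$, where $0\le a<b$. Let $T>0$, and put*
$$\phi=\frac{f'}f,\qquad\chi=\frac{|\phi|^2}{T^2+|\phi|^2},\qquad S=\int_\Omega\frac{T^2|\phi'|^2}{(T^2+|\phi|^2)^2}.$$
*Then*
$$\int_\Omega\chi\le2\,|\Omega\cap\{\operatorname{Re}f<0\}|+\frac{Cb}T\,(1+\sqrt S).$$

*Proof.* Away from the zeros and poles of $f$, let $\psi$ be a local branch of $\arg f$. It is harmonic, and $|\nabla\psi|=|\phi|$. The function $\Sigma=\arcsin(\sin\psi)$ is single-valued and locally Lipschitz. It satisfies $|\Sigma|\le\pi/2$ and $\nabla\Sigma=\operatorname{sgn}(\operatorname{Re}f)\nabla\psi$ almost everywhere.

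The vector field $J=\nabla\psi/(T^2+|\phi|^2)$ satisfies
$$|J|\le\frac1{2T},\qquad|\operatorname{div}J|\le\frac{2|\phi'|}{T^2+|\phi|^2},\qquad\nabla\Sigma\cdot J=\operatorname{sgn}(\operatorname{Re}f)\,\chi.$$
Apply the divergence theorem to $\Sigma J$ on $\Omega$, with small discs about the zeros and poles removed. Since $\Sigma J$ is bounded, the small circles contribute nothing in the limit. By Cauchy–Schwarz,
$$\int_\Omega\operatorname{sgn}(\operatorname{Re}f)\,\chi\le\frac{\pi^2b}T+\frac\pi T\sqrt{\pi b^2S}.$$
Finally, $\chi\le\operatorname{sgn}(\operatorname{Re}f)\chi+2\cdot\mathbf 1_{\{\operatorname{Re}f<0\}}$ almost everywhere. ∎

The second lemma is a De Giorgi-type iteration. For a disc $\Delta$, let $\frac12\Delta$ be the concentric disc of half the radius.

**Lemma 7.** *Let $V$ be Lipschitz and subharmonic on a disc $\Delta$ of radius $d$, with $0\le V\le M$. Suppose $|\{|\nabla V|>T\}|\le\eta d^2$. Then, for each integer $N\ge1$ and each disc $\Delta'\subset\frac12\Delta$ of radius $d/4$,*
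$$\sup_{\frac12\Delta}V\le\sup_{\Delta'}V+C_N(\eta^NM+Td),$$
*where $C_N$ depends only on $N$.*

*Proof.* We may assume $\Delta=\mathbb D$ and $\eta\le\pi$. Put $W=(V-\sup_{\Delta'}V)^+$, $w(s)=\sup_{D_s}W$ and $h=1/(8N)$. The function $W$ is nonnegative and subharmonic, and it vanishes on $\Delta'$.

Let $1/2\le s\le1-2h$. Use in turn the sub-mean value, Poincaré, Cauchy–Schwarz and Caccioppoli inequalities:
$$\begin{aligned}w(s)&\le C_N\int_{D_{s+h}}W\le C_N\int_{D_{s+h}}|\nabla W|\\&\le C_N\big(T+\sqrt\eta\,\|\nabla W\|_{L^2(D_{s+h})}\big)\le C_N\big(T+\sqrt\eta\,w(s+2h)\big).\end{aligned}$$
Iterating $2N$ times from $s=1/2$ proves the lemma. ∎

## 4. Proof of Theorem 3

Multiply $f$ by a positive constant so that $\max_{\mathbb T}|f|=1$. Put
$$v=\log|f|,\qquad\phi=f'/f,\qquad M(r)=\max_{|z|=r}v,\qquad A(r)=|D_r\cap\{\operatorname{Re}f<0\}|.$$
Thus $|\nabla v|=|\phi|$ and $M(1)=0$. The function $M$ is increasing, and convex in $\log r$.

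If $f$ is a monomial, then $A(R)=\pi R^2/2$ and the theorem is trivial. Assume it is not. Then $|f|$ is constant on at most one circle centred at $0$. Indeed, reflection in two such circles would give $f(\lambda z)=\mathrm{const}\cdot f(z)$ with $\lambda>1$.

Below, $r_0$ is a large absolute constant, which we may increase finitely many times. We may assume $R\ge r_0$, and we always take $r\le R$.

### 4.1. The set where the gradient is large

Define
$$G_r=\{z\in D_{r-1}:|\phi(z)|>M(r)^{3/4}\}.$$

**Lemma 8.** *If $r\ge r_0$ and $A(r)\le10r$, then $M(r)\ge e^{cr}$, and*
$$|G_r\cap\{a<|z|<b\}|\le2\big(A(b)-A(a)\big)+e^{-cr}\qquad(0\le a<b\le r-1).\tag{2}$$

*Proof.* Write $h=\operatorname{Re}f$ and $M=M(r)$. Since $h(0)\le0$ and $A(r)<|D_{r/10}|$, the function $h$ has a zero $z_0\in D_{r/10}$. Since $f(0)$ is real, the Schwarz integral formula gives $\max_{|z|=2}|h|\ge1/3$.

The disc $\Delta$ with centre $z_0$ and radius $r/2$ lies in $D_r$, and $\frac12\Delta\supset D_2$. Applying (N1) in $\Delta$ gives $10r\ge cr^2/\log(3+M)$. Hence $M\ge e^{cr}$.

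Put $T=M^{2/3}$ and $U=\frac12\log(|f|^2+|f'|^2/T^2)$. This function is subharmonic, and away from the zeros of $f$ its Laplacian equals
$$\frac{2T^2|\phi'|^2}{(T^2+|\phi|^2)^2}.$$
By Cauchy's estimate, $U\le M+\log3$ on $D_{r-1/2}$. Also $U(z_1)\ge0$ for some $z_1\in\mathbb T$. The Green function of $D_{r-1/2}$ with pole $z_1$ is at least $c/r$ on $D_{r-1}$. So the Poisson–Jensen formula shows that the Riesz mass of $U$ in $D_{r-1}$ is at most $CrM$.

Thus Lemma 6 applies with $S\le CrM$. Since $\mathbf 1_{G_r}\le\chi+M^{-1/6}$, we obtain (2) with error term $Cr^2M^{-1/6}$. This is at most $e^{-cr}$. ∎

### 4.2. Regular radii

For $K\ge1$, call $r$ **$K$-regular** if
$$A(r)-A(r-s)\le K+\pi s\qquad(0\le s\le r).$$

**Lemma 9.** *There is an absolute constant $C_2$ with the following property. If $r\ge r_0$ is $K$-regular and $K\le\sqrt r$, then*

(i) $M(r-C_2K)\le M(r)/2$;

(ii) $\min_{|z|=\rho}v\le r^{-9}M(r)$ *for every* $\rho\in[r-3,r-2]$.

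*Proof.* Write $M=M(r)$, $G=G_r$ and $r'=r-1$. Since $A(r)\le10r$, Lemma 8 applies. It gives $M\ge e^{cr}$ and
$$|G|\le Cr,\qquad|G\cap\{|z|>r'-2d\}|\le CKd\quad(d\ge1).\tag{3}$$
We use Lemma 7 with $V=v^+$, $T=M^{3/4}$ and $N=30$.

First apply it on $D_{r'}$. This gives $M(r'/2)-M(r'/4)\le Cr^{-30}M$. By convexity in $\log r$ and $M(1)=0$,
$$M(r'/2)\le Cr^{-29}M.\tag{4}$$

Next fix an angle $\theta$ and a number $d_0\in[1,r'/2]$. Put $d_j=2^jd_0$, and let $m$ be the first index with $d_m\ge r'/2$. For $0\le j\le m$ define:

* $\Delta_j\subset D_{r'}$, the disc with centre $(r'-d_j)e^{i\theta}$ and radius $d_j$;
* $\Delta_j'$, the disc with centre $(r'-\frac54d_j)e^{i\theta}$ and radius $d_j/4$;
* $\eta_j(\theta)=|G\cap\Delta_j|/d_j^2$.

We have $\Delta_j'\subset\frac12\Delta_j$ for all $j$, and $\Delta_j'\subset\frac12\Delta_{j+1}$ for $j<m$. Also $\Delta_m'\subset D_{r'/2}$. Applying Lemma 7 along this chain, and then (4), we get
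$$v\big((r'-d_0)e^{i\theta}\big)\le CM\Big(r^{-29}+\sum_{j=0}^m\eta_j(\theta)^{30}\Big).\tag{5}$$

By (3), $\eta_j(\theta)\le CK/d_j$ for every $\theta$. Taking $d_0=C_2K-1$ with $C_2$ large proves (i).

For (ii), take $d_0=r'-\rho\in[1,2]$. A given point belongs to $\Delta_j$ only for a set of $\theta$ of measure at most $Cd_j/r$. By (3), the mean of $\eta_j$ over $\theta$ is therefore at most $CK/r$. So for some $\theta$,
$$\sum_j\eta_j(\theta)\le\frac{CK\log r}r\le r^{-1/3}.$$
For this $\theta$, the right side of (5) is at most $Cr^{-10}M\le r^{-9}M$. ∎

### 4.3. A length–area inequality

Let $n(r,w)$ be the number of solutions of $f=w$ in $D_r$, counted with multiplicity. For $x\ge0$ define
$$Y(r,x)=\frac12\int_0^{2\pi}n(r,e^{x+i\alpha})\,d\alpha,\qquad L(r)=\frac2\pi\int_0^\infty\!\!\int_0^{Y(r,x)}\frac{dy\,dx}{1+x^2+y^2}.$$
Both are nondecreasing in $r$, and $Y(r,x)=0$ when $x\ge M(r)$. Define
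$$\mu(z)=\frac{|\phi(z)|}{\sqrt{1+v(z)^2+Y(|z|,v(z))^2}}\quad\text{if }v(z)>0,$$
and $\mu(z)=0$ otherwise.

**Lemma 10.**

(a) *We have $\int_{D_r}\mu^2=\pi L(r)$. In particular, $L$ is continuous.*

(b) *If $r\ge3$, then $Y(r,x)\ge M(r-1)/r^2$ for $0\le x\le M(r-1)/2$, and*
$$\log M(r-1)-2\log r\le L(r)\le\log(1+2M(r)).\tag{6}$$

(c) *Suppose that $v$ is not constant on $|z|=r$, that $1\le x_0<M(r)$, and that $\min_{|z|=r}v\le x_0$. Then*
$$\int_{|z|=r}\mu\,|dz|\ge2\Big(1-\frac1{x_0}\Big)\arctan\frac{Y(r,x_0)}{x_0}.$$

*Proof.* (a) The Jacobian of a local branch of $\log f$ is $|\phi|^2$. Changing variables,
$$\int_{D_r}\mu^2=\int_0^\infty\!\!\int_0^{2\pi}\sum_{\substack{|z|<r\\f(z)=e^{x+i\alpha}}}\frac{d\alpha\,dx}{1+x^2+Y(|z|,x)^2}=\int_0^\infty\!\!\int_{[0,r)}\frac{2\,d_sY(s,x)}{1+x^2+Y(s,x)^2}\,dx.$$
The function $Y(\cdot,x)$ can jump at $s$ only if $v\equiv x$ on $|z|=s$. So it is continuous for all but at most one $x$. Substituting $y=Y(s,x)$ gives (a).

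(b) Average Jensen's formula for $f-e^{x+i\alpha}$ over $\alpha$. Since $v(0)\le0\le x$, and $Y(s,x)=0$ for $s\le1$, we get
$$\frac1{2\pi}\int_0^{2\pi}(v(re^{i\theta})-x)^+\,d\theta=\frac1\pi\int_1^rY(s,x)\frac{ds}s\le\frac{\log r}\pi\,Y(r,x).$$
By Poisson majorization, the left side is at least $(M(r-1)-x)/(2r)$. This gives the bound for $Y$.

It follows that the domain of integration defining $L(r)$ contains the quarter disc of radius $M(r-1)/r^2$ about the origin. This domain is also contained in $[0,M(r)]\times[0,\infty)$. Integrating over these two sets gives (6).

(c) On the circle $z=re^{i\theta}$, write $\psi_\theta=\partial_\theta\arg f=\operatorname{Re}(z\phi)$. Average the argument principle for $f-w$ over $|w|=e^x$. The mean of $1/(f-w)$ is $\mathbf 1_{\{v>x\}}/f$. Fubini's theorem applies because the mean of $1/|f-w|$ has only finitely many singularities in $\theta$, all logarithmic. We obtain
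$$Y(r,x)=\frac12\int_{\{\theta:\,v>x\}}\psi_\theta\,d\theta.$$
By analyticity, $v_\theta$ has finitely many zeros on $\{v\ge x_0\}$. So $Y(r,\cdot)$ is absolutely continuous on $[x_0,M(r)]$, and
$$-2\,\partial_xY=\sum_{\theta:\,v=x}\frac{\psi_\theta}{|v_\theta|}\qquad\text{for almost every }x.$$

Put $\zeta(x)=x+iY(r,x)$. Each level $x\in(x_0,M(r))$ is attained at least twice on the circle. Hence the triangle inequality gives
$$\sum_{\theta:\,v=x}\Big|1+i\frac{\psi_\theta}{|v_\theta|}\Big|\ge2|\zeta'(x)|.$$
Since $|\phi|\,|dz|=(v_\theta^2+\psi_\theta^2)^{1/2}d\theta$ and $|\zeta|\ge x_0$, it follows that
$$\int_{|z|=r}\mu\,|dz|\ge2\int_{x_0}^{M(r)}\frac{|\zeta'|\,dx}{\sqrt{1+|\zeta|^2}}\ge2\Big(1-\frac1{x_0}\Big)\int_{x_0}^{M(r)}\Big|\frac{\zeta'}\zeta\Big|\,dx.$$
The last integral is at least $\arg\zeta(x_0)$, because $\zeta(M(r))$ is real and positive. ∎

### 4.4. An almost monotone quantity

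Define
$$Q(r)=L(r)+\frac2\pi A(r)-2r.$$
This function is continuous, $Q(0)=0$, and $Q(r)+2r$ is nondecreasing.

**Lemma 11.** *If $r\ge r_0$ is $5\pi$-regular and $M(r)\le r^3M(r-4)$, then*
$$Q(r-2)-Q(r-3)\ge-r^{-2}.$$

*Proof.* Write $M=M(r)$ and $\Omega=\{r-3<|z|<r-2\}$. By Lemma 8, $M\ge e^{cr}$.

Let $r-3<\rho<r-2$. Then $M(\rho-1)\ge r^{-3}M$, so Lemma 10(b) gives
$$Y(\rho,x)\ge r^{-5}M\qquad(0\le x\le r^{-3}M/2).$$
Consequently $\sqrt{x^2+Y(\rho,x)^2}\ge r^{-5}M$ for all $x\ge0$. Hence $\mu\le r^5M^{-1/4}\le e^{-cr}$ on $\Omega\setminus G_r$.

By Lemma 9(ii), we can apply Lemma 10(c) with $x_0=r^{-9}M$, for all but at most one $\rho$. It gives
$$\int_{|z|=\rho}\mu\,|dz|\ge2(1-r^9/M)\arctan(r^4)\ge\pi-Cr^{-4}.$$
Integrate in $\rho$, and use $2\mu\le\mu^2+1$, Lemma 10(a) and (2):
$$\begin{aligned}2\pi-Cr^{-4}&\le2\int_{\Omega\cap G_r}\mu\le\int_\Omega\mu^2+|\Omega\cap G_r|\\&\le\pi\big(L(r-2)-L(r-3)\big)+2\big(A(r-2)-A(r-3)\big)+e^{-cr}.\end{aligned}$$
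Dividing by $\pi$ proves the lemma. ∎

A stopping-time argument now removes the hypotheses of Lemma 11.

**Lemma 12.** *There is an absolute constant $C_0$ such that $Q\ge-C_0$ on $[0,R]$.*

*Proof.* Let $H$ be a large absolute constant, and suppose that $Q$ takes the value $-H-10$. Let $b$ be the first radius at which it does. Let $a<b$ be the last radius before $b$ with $Q(a)=-H$. Then $a\ge H/2$ and $b-a\ge5$.

For $r\in[a,b]$ and $0\le s\le r$ we have $Q(r)-Q(r-s)\le10$. That is,
$$L(r)-L(r-s)+\frac2\pi\big(A(r)-A(r-s)\big)\le10+2s.$$
So each $r\in[a,b]$ is $5\pi$-regular, and $M(r)\ge e^{cr}$ by Lemma 8. For $r\in[a,b-1]$, the same inequality and (6) give
$$\log M(r)-2\log(r+1)\le L(r+1)\le L(r-4)+20\le\log(1+2M(r-4))+20.$$
If $H$ is large, these facts imply $M(r)\le r^3M(r-4)$.

Let $k=\lfloor b-a\rfloor-3$. Lemma 11 applies at $r=a+3,\dots,a+k+2$, and summing gives $Q(a+k)\ge-H-1$. Since $b-(a+k)<4$, we get $Q(b)\ge-H-9$. This is a contradiction. ∎

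### 4.5. Completion of the proof

Put $K_0=Q(R)+C_0\ge0$ and $K=1+2K_0$. By Lemma 12, $Q(R)-Q(R-s)\le K_0$ for $0\le s\le R$. So $R$ is $K$-regular.

Recall that $\delta=M(R+1)-M(R)$. By convexity in $\log r$,
$$M(R)-M(\rho)\le2R\,\delta\log(R/\rho)\qquad(1\le\rho\le R).$$
If $K>\sqrt R$, take $\rho=1$. If $K\le\sqrt R$, take $\rho=R-C_2K\ge R/2$ and use Lemma 9(i). In both cases $M(R)\le CK^3\delta$.

By (6), $L(R)\le\log(2+\delta)+3\log K+C$. Therefore
$$\log(2+\delta)+\frac2\pi A(R)-2R\ge K_0-3\log(1+2K_0)-C.$$
The right side is bounded below for $K_0\ge0$. This proves Theorem 3. ∎

**Proof of Corollary 4.** Define $R$ by $|\{h<0\}\cap\mathbb D|=\pi/(2R)$. We may assume $R\ge4$. Let $g$ be holomorphic with $\operatorname{Re}g=h$ and $g(0)=0$. Apply Theorem 3 to $g(z/R)$, with $R-2$ in place of $R$.

The Schwarz integral formula gives $|g|\le2R\sup_{\mathbb D}|h|$ on $|z|=1-1/R$. So $\delta\le\beta^*(h)+\log2R$, and
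$$R\le\log(2+\beta^*(h)+\log2R)+C.$$
This implies $R\le\log\beta^*(h)+C$.

For sharpness, take $h(z)=\operatorname{Re}F(Rz)$ with $R$ large. By Lemma 5, $\log\beta^*(h)\le R+C$ and $|\{h<0\}\cap\mathbb D|\le\pi/(2R)+C/R^2$. ∎

## 5. The lower bound for polynomials

Let $p(z)=\prod_{j=1}^n(z-a_j)\in\mathcal P_n(\overline{\mathbb D})$, and put
$$q(z)=\prod_{j=1}^n(1-\bar a_jz).$$
Then $q$ has no zeros in $\mathbb D$. The quotient $p/q$ is a finite Blaschke product, possibly constant, so $|p|\le|q|$ in $\mathbb D$. Let $g=\log q$ in $\mathbb D$, with $g(0)=0$. Then
$$|g(z)|\le n\log\frac1{1-|z|}.\tag{7}$$
The function $g$ is nonconstant unless $p=z^n$, in which case $|\Lambda_p(1)|=\pi$.

### 5.1. The boundary layer

**Lemma 13.** *Let $n$ be large and $|\Lambda_p(1)|<\pi/4$. Suppose $|g|\le e^{-\beta}$ on $\overline{D_\rho}$, where $1/2\le\rho<1$ and $\beta\ge n^{3/4}$. Then*
$$\sum_j(1-|a_j|)\le6e^{-\beta}\qquad\text{and}\qquad|\Lambda_p(1)\cap\{\rho<|z|<1\}|\ge\frac{c\beta}n.$$

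*Proof.* There is a point $z_0\in D_{1/2}$ with $|p(z_0)|\ge1$. Using $-\log s\ge(1-s^2)/2$, we get
$$e^{-\beta}\ge\log\Big|\frac{q(z_0)}{p(z_0)}\Big|\ge\frac12\sum_j\frac{(1-|a_j|^2)(1-|z_0|^2)}{|1-\bar a_jz_0|^2}\ge\frac16\sum_j(1-|a_j|).$$
This is the first claim. It implies $|p(0)|\ge9/10$.

Let $m$ be normalized arc length on $\mathbb T$. On $\mathbb T$ we have $p=z^n\bar q$. Hence
$$\frac9{10}\le|p(0)|=\Big|\int_{\mathbb T}\frac pq\,dm\Big|=\Big|\int_{\mathbb T}z^n\Big(\frac{\bar q}q-1\Big)dm\Big|\le\int_{\mathbb T}\Big|\frac{\bar q}q-1\Big|\,dm.$$

Put $f=(q-1)/(q+1)$ and $\phi=f'/f$. The rational function $f$ has degree at most $n$, and $\operatorname{Re}f<0$ exactly where $|q|<1$.

Where $|f|\le1/10$, we have $|\arg q|\le2\arcsin(1/10)$, and so $|\bar q/q-1|\le1/2$. Elsewhere $|\bar q/q-1|\le2$. Therefore $|f|>1/10$ on a subset of $\mathbb T$ of $m$-measure at least $1/5$. On $|z|=\rho$, in contrast, $|f|=|\tanh(g/2)|\le e^{-\beta}$.

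So along at least one fifth of the radii, $\log|f|$ crosses the interval $[-\beta,-\beta/2]$ inside the annulus $\Omega=\{\rho<|z|<1\}$. Let
$$W=\{z\in\Omega:-\beta<\log|f(z)|<-\beta/2\}.$$
Then $\int_W|\phi|\ge c\beta$. Since $f$ takes each value at most $n$ times, we also have $\int_W|\phi|^2\le\pi n\beta$.

Take $T=\sqrt{n\beta}$ in Lemma 6. By Cauchy–Schwarz,
$$c\beta^2\le\int_W\chi\cdot\int_W(T^2+|\phi|^2)\le2\pi n\beta\int_\Omega\chi.$$
The rational function $\phi/T$ has degree at most $2n$. The quantity $S$ is the spherical area of the image of $\Omega$ under it, counted with multiplicity, so $S\le2\pi n$. Lemma 6 now gives
$$|\Omega\cap\{|q|<1\}|\ge c\beta/n-C\beta^{-1/2}.$$
Since $\beta\ge n^{3/4}$, the last term is $o(\beta/n)$. As $|p|\le|q|$ in $\mathbb D$, the second claim follows. ∎

### 5.2. Completion of the proof of Theorem 1

Let $1\le t\le e^{\sqrt n}$, and define $R$ by $|\Lambda_p(t)|=\pi/(2R)$. We must show that $R\le\log B+C$. We may assume $R\ge4$. Put
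$$\rho=1-2/R,\qquad a_{\rm out}=|\Lambda_p(t)\cap\{\rho<|z|<1\}|.$$

Apply Theorem 3 to $g(z/R)-\log t$, with $R-2$ in place of $R$. Since $|p|\le|q|$, the set in that theorem has area at most $R^2(|\Lambda_p(t)|-a_{\rm out})$. We obtain
$$R+\frac2\pi R^2a_{\rm out}\le\log(2+\delta)+C,\qquad\delta=\log\frac{\max_{|z|=1-1/R}|g-\log t|}{\max_{|z|=\rho}|g-\log t|}.\tag{8}$$

**The case $t>1$.** The denominator in (8) is at least $\log t$. By (7),
$$\delta\le\log(n/\log t)+\log(1+\log R).$$
Thus $e^R\le C(\log(n/\log t)+R)$, which gives
$$R\le\log\log(n/\log t)+C.\tag{9}$$

**The case $t=1$.** We may assume $R\ge\frac45\log n$. Define $\beta$ by $\max_{|z|=\rho}|g|=e^{-\beta}$. By (7), for large $n$,
$$2+\delta\le2+\beta+\log(n\log R)\le\beta+3R.$$
Then (8) gives $\beta\ge ce^R\ge n^{3/4}$, and hence $2+\delta\le2\beta$. Lemma 13 gives $a_{\rm out}\ge c\beta/n$.

Put $\xi=R^2\beta/n$. Inequality (8) now yields
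$$R+2\log R+(c\xi-\log\xi)\le\log n+C.\tag{10}$$
The function $c\xi-\log\xi$ is bounded below on $(0,\infty)$, and $\log R\ge\log\log n-1$. Hence
$$R\le\log n-2\log\log n+C.\tag{11}$$

Since $\Lambda_p(t)\supset\Lambda_p(1)$, the bound (11) holds for every $t\ge1$. Together, (9) and (11) give $R\le\log B+C$. With Section 2, this proves Theorem 1. ∎

## 6. Proof of Theorem 2

Minimizers exist, because Fatou's lemma shows that the area is lower semicontinuous as a function of the zeros. Let $n$ be large, let $p$ be a minimizer over $\mathcal P_n(\overline{\mathbb D})$, and write $\Lambda=\Lambda_p(1)$. We keep the notation of Section 5.2, with $t=1$.

**Step 1: the minimizer is nearly constant inside the disc.** By Theorem 1, $R=\log n-2\log\log n+O(1)$. So (10) gives $c\xi-\log\xi\le C$. This forces $\xi\asymp1$, that is, $\beta\asymp n/\log^2n$. Put $\eta=e^{-\beta}$. By the definition of $\beta$ and Lemma 13,
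$$\eta\le e^{-cn/\log^2n},\qquad|g(z)|\le\eta\ \ \Big(|z|\le1-\frac3{\log n}\Big),\qquad\sum_j(1-|a_j|)\le6\eta.\tag{12}$$

Thus $u=\log|p|$ is harmonic in $D_{3/4}$, with $u\le\eta$ there and $u(0)\ge-12\eta$. The gradient estimate for the nonnegative harmonic function $\eta-u$ gives
$$|\nabla u|\le C\eta\qquad\text{on }D_{1/2}.\tag{13}$$

**Step 2: moving one zero to the circle.** Suppose $p$ has a zero in $\mathbb D$. After a rotation, this zero is $a=1-\varepsilon$ with $0<\varepsilon\le6\eta$. Put
$$\tilde p(z)=p(z)\,\frac{z-1}{z-a},\qquad\tilde\Lambda=\Lambda_{\tilde p}(1).$$
We have
$$|z-1|^2-|z-a|^2=\varepsilon(1+a-2\operatorname{Re}z).$$
So $|\tilde p|\ge|p|$ on $D_a$. Moreover $\log|\tilde p|\ge u+c_1\varepsilon$ on $D_{1/2}$, for an absolute constant $c_1>0$. Therefore, with
$$Z=\{z\in D_{1/2}:-c_1\varepsilon<u(z)<0\},$$
we have $|\tilde\Lambda\cap D_a|\le|\Lambda\cap D_a|-|Z|$.

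For $|z|\ge1$ we have $|z/a-1|\ge|z-a|$, and $|z/a-a_j|\ge|z-a_j|$ for every $j$. Hence $|\tilde p(z/a)|\ge|p(z)|$, and so
$$|\tilde\Lambda\setminus D_{1/a}|\le a^{-2}|\Lambda\setminus\mathbb D|.$$
The remaining annulus $\{a\le|z|<1/a\}$ has area at most $C\varepsilon$. Altogether,
$$|\tilde\Lambda|\le|\Lambda|-|Z|+C\varepsilon.$$
By minimality, $|Z|\le C\varepsilon$.

**Step 3: a contradiction.** The function $W=\min\{\max(-u,0),c_1\varepsilon\}$ vanishes outside $\Lambda$, and so on at least half of $D_{1/2}$. Its gradient vanishes almost everywhere on $D_{1/2}\setminus Z$. Poincaré's inequality and (13) give
$$c_1\varepsilon\big(|\Lambda\cap D_{1/2}|-|Z|\big)\le\int_{D_{1/2}}W\le C\int_{D_{1/2}}|\nabla W|\le C\eta|Z|\le C\eta\varepsilon.$$
Hence $|\Lambda\cap D_{1/2}|\le C\eta$.

On the other hand, $\log|q|$ is a nonzero harmonic function in $\mathbb D$ that vanishes at $0$. It has at most $2n$ sign changes on $|z|=1/2$, because there $|q|^2-1$ is a trigonometric polynomial of degree at most $n$. By (N2),
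$$|\Lambda\cap D_{1/2}|\ge|\{|q|<1\}\cap D_{1/2}|\ge c/\log n.$$
For large $n$ this contradicts the bound on $\eta$ in (12).

So all zeros of $p$ lie on $\mathbb T$. Then $p/p(0)=q=e^g$, and the estimate in Theorem 2 follows from (12). ∎
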